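\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\ee}{\mathbf e}
\newcommand{\Lt}{\mathfrak t}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\Ch}{\operatorname{CC}}

\title{Torsion cosets in tori of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

In this article we count the solutions in roots of unity of polynomial equations in many variables. A \emph{torsion coset} of $\Gm^n$ is the translate of a subtorus by a point of finite order. By Laurent's theorem \cite{Laurent}, a closed subvariety $V$ of $\Gm^n$ over $\CC$ contains only finitely many maximal torsion cosets. Let $\mathcal N(n,\delta)$ be the largest number of them when $V$ is defined by polynomials of total degree at most $\delta$. We allow $V$ to be reducible, and we impose no condition on the number of polynomials or on their coefficients.

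\begin{problem}\label{problem}
Determine the order of magnitude of $\log\mathcal N(n,\delta)$ as a function of both $n$ and $\delta$.
\end{problem}

Bounds that are independent of the coefficients were given by Bombieri and Zannier \cite{BZ} and by Schmidt \cite{Schmidt}. For fixed $n$ the situation is well understood. Plane curves were treated by Ruppert \cite{Ruppert} and by Beukers and Smyth \cite{BS}. Amoroso and Viada \cite{AV} bounded the number of isolated torsion points by
\[
\delta^n\bigl(200n^5\log(n^2\delta)\bigr)^{n^2(n-1)^2}.
\]
Mart\'{\i}nez \cite{Martinez} removed the logarithm and proved conjectures of Ruppert and of Aliev and Smyth \cite{AS}. His theorem gives
\begin{equation}\label{eq:martinez}
\mathcal N(n,\delta)\le \exp(O(n^3))\,\delta^n .
\end{equation}

The dependence on $n$ in these results is far from what examples suggest. The proofs cut down $V$ one dimension at a time, and each cut multiplies the degree of the next equation by a large factor. Even for hyperplanes, Evertse's bound \cite{Evertse} for the number of isolated torsion points is $(n+1)^{3(n+1)^2}$. On the other side, when $n+1$ is prime, the hypersurface $1+x_1^\delta+\cdots+x_n^\delta=0$ has $n!\,\delta^n$ evident isolated torsion points. We show that this example has the right size, up to a constant in the exponent. Degrees of subvarieties of $\Gm^n$ are those of their closures in $\PP^n$.

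\begin{theorem}\label{main}
There is an absolute constant $c$ with the following property. Let $n$ and $\delta$ be positive integers, and let $V\subset\Gm^n$ be defined by complex polynomials of degree at most $\delta$. Then
\[
\sum_B \deg(B)\,\delta^{\dim B}\le\bigl(c\,n^{11}\delta^2\log(2\delta)\bigr)^n ,
\]
where $B$ runs through the maximal torsion cosets contained in $V$.
\end{theorem}

This solves Problem~\ref{problem}.

\begin{corollary}\label{order}
There are absolute constants $c',c''>0$ such that, for all $n\ge2$ and $\delta\ge1$,
\[
(n\delta)^{c'n}\le\mathcal N(n,\delta)\le(n\delta)^{c''n}.
\]
\end{corollary}

The proof has an arithmetic half and a geometric half. The first compares the size of a Galois orbit with the degree of a polynomial, a principle that goes back to the arguments of Ihara, Serre and Tate in \cite{Lang}. We apply it to a determinant, in order to replace a root of unity by a variable. The second half counts solutions of an algebraic differential equation, as Hrushovski and Pillay \cite{HP} and Binyamini \cite{Bin2} did for transcendental points. Here we rely on Gabrielov's formula \cite{Gabrielov} for orders of vanishing along a vector field. The idea of estimating the terms of that formula by algebraic cycles of controlled degree is due to Binyamini \cite{Bin1}.

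We do not obtain the best constants in Corollary~\ref{order}. In particular, the exponent of $\delta$ in Theorem~\ref{main} is $2n$, so that \eqref{eq:martinez} remains better when $\log\delta$ is large compared with $n^2$. We have not been able to prove the bound $n^{O(n)}\delta^n$, which would contain both results. Our argument gives it only for the torsion points in a box of side about $1/(n^2\delta\log 2\delta)$.

\section{The strategy}

We begin with a reduction to finite sets of points.

\begin{proposition}\label{finite}
Let $Q\ge1$. Suppose that every finite set of torsion points of $V$ can be covered by torsion cosets $B'\subset V$ with $\sum\deg(B')\delta^{\dim B'}\le Q$. Then the maximal torsion cosets of $V$ satisfy the same inequality.
\end{proposition}

\begin{proof}
Torsion points are Zariski dense in a torsion coset. Hence there is a finite set $S$ of torsion points of $V$ such that every polynomial of degree at most $Q$ that vanishes on $S$ vanishes on all maximal torsion cosets. Cover $S$ by cosets $B'$ as in the hypothesis. An irreducible variety is cut out, as a set, by polynomials whose degree does not exceed its own. Taking products, we see that $\bigcup B'$ is cut out in degree at most $Q$. So each maximal torsion coset lies in one of the $B'$, and is therefore equal to it.
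\end{proof}

For $v\in\QQ^n$ put $\ee(v)=(e^{2\pi iv_1},\dots,e^{2\pi iv_n})$. For $u,b\in\ZZ^n$ write $x^u=x_1^{u_1}\cdots x_n^{u_n}$ and $z^b=(z^{b_1},\dots,z^{b_n})$. To a nonempty affine subspace $A\subset\QQ^n$ we attach the subtorus $T_A$ whose cocharacters are the integral vectors parallel to $A$, and the torsion coset $B_A=\ee(v)T_A$, where $v$ is any element of $A$. For a subtorus $T$, let $P_k(T)$ be the space of restrictions to $T$ of the polynomials of degree at most $k$. It has a basis consisting of characters.

The proof of Theorem~\ref{main} now runs as follows. We divide the unit cube into small cubes and consider a finite set $\Sigma\subset\QQ^n$ in one of them, with $\ee(\Sigma)\subset V$. Suppose that $\Sigma\subset A$ and that $B_A$ is not contained in $V$. Then the matrix of values on $\ee(\Sigma)$ of the monomials of degree at most $L=3n\delta$ has rank less than $\frac12\dim P_L(T_A)$. Its entries are powers of one root of unity $\zeta$, which we replace by a variable $z$. Its minors of size $\dim P_L(T_A)$ vanish to high order at all conjugates of $\zeta$, and they have small degree because the cube is small. So they vanish identically. This is done in Section~\ref{sec:galois}. The outcome is a hypersurface in $\Gm\times T_A$, of degree at most $L$ along $T_A$, that contains a one-parameter subgroup for each point of $\Sigma$.

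In Section~\ref{sec:subgroups} we show that such one-parameter subgroups lie in few proper affine subspaces, at a cost of $n^{O(1)}L$ for each dimension lost. This rests on a degree bound, proved in Section~\ref{sec:invariant}, for the set of trajectories of a vector field on which a polynomial $F$ vanishes identically. Gabrielov's formula applies only to finite orders of vanishing, so we apply it to $F+(z-1)^K$ and let $K$ tend to infinity. Induction on $\dim A$ then finishes the proof in Section~\ref{sec:proof}.

\section{Some preliminaries}

\subsection{Degrees and Hilbert functions}\label{sub:degrees}
We use three standard facts from intersection theory \cite[Chs.~8, 10--12]{Fulton}.
\begin{enumerate}
\item Let $Y\subset\Gm^n$ be irreducible, and let $Y'$ be an irreducible component of its intersection with any family of hypersurfaces of degree at most $L$. Then $\deg(Y')L^{\dim Y'}\le\deg(Y)L^{\dim Y}$.
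\item On a projective variety of dimension $r$, take sections of $r$ globally generated line bundles. The number of their isolated common zeros in the smooth locus, counted with multiplicity, is at most the intersection number of the bundles.
\item In a smooth variety, let an algebraic family of effective cycles $\Lambda_\epsilon$ have limit $\Lambda_0$, and let $\Gamma$ be a subvariety of complementary dimension. Suppose that $\Gamma$ meets $\Lambda_0$ at an isolated point, with multiplicity $m$. Then, for small $\epsilon$, it meets $\Lambda_\epsilon$ near that point in a finite set of total multiplicity $m$.
\end{enumerate}

\begin{lemma}\label{hilbert}
Let $T\subset\Gm^n$ be a subtorus, let $H(k)=\dim P_k(T)$, and let $L=3n\delta$. Then $H(L-\delta)>H(L)/2$ and $H(L)\le(11\delta)^n$.
\end{lemma}

\begin{proof}
Choose an initial ideal of the homogeneous ideal of the closure of $T$. Let $E_k$ be the set of exponents $(u_0,\dots,u_n)$ of the monomials of degree $k$ outside it, so that $|E_k|=H(k)$. Lowering a positive coordinate of an element of $E_k$ by one gives an element of $E_{k-1}$. Hence
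\[
kH(k)=\sum_{u\in E_k}\sum_{i=0}^nu_i\le\sum_{u\in E_{k-1}}\sum_{i=0}^n(u_i+1)=(n+k)H(k-1).
\]
It follows that $H(L-\delta)/H(L)\ge1-n\delta/(n+L-\delta+1)>1/2$. Finally, $H(L)\le\binom{n+L}{n}\le(e(1+3\delta))^n\le(11\delta)^n$.
\end{proof}

\subsection{Constructible functions and conormal cycles}
Let $X$ be a smooth complex variety. For an irreducible closed subvariety $Y$, let $T_Y^*X\subset T^*X$ be the closure of the conormal bundle of its smooth locus. Let $\Eu_Y$ be MacPherson's Euler obstruction \cite{MacPherson}, a constructible function that vanishes outside $Y$ and equals $1$ at the smooth points of $Y$. Every constructible function $\psi\colon X\to\ZZ$ is uniquely a finite sum $\sum_Ym_Y(\psi)\Eu_Y$, and its characteristic cycle is
\[
\Ch(\psi)=\sum_Y(-1)^{\dim Y}m_Y(\psi)\,[T_Y^*X].
\]
Note that $m_W(1_Z)=1$ if $W$ is an irreducible component of a closed set $Z$.

Let $X_\epsilon\subset X$ be the fibres of a closed subvariety of $X\times\mathbb A^1$. For $p\in X$, let $\psi(p)$ be the Euler characteristic of the intersection of $X_\epsilon$ with a closed ball of radius $\rho$ around $p$, where $0<|\epsilon|\ll\rho\ll1$. This defines a constructible function, which we call the \emph{nearby function} of the family.

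\begin{theorem}[Sabbah \cite{Sabbah}, Ginsburg \cite{Ginsburg}]\label{cc}
\leavevmode
\begin{enumerate}
\item Suppose that $X_\epsilon$ is smooth of pure dimension $r$ for all but finitely many $\epsilon$, and let $\psi$ be the nearby function. Then
\[
\lim_{\epsilon\to0}\,[T^*_{X_\epsilon}X]=(-1)^r\Ch(\psi).
\]
\item Let $f$ be a regular function on $X$, let $U=\{f\ne0\}$, and let $\psi$ be any constructible function. Then
\[
\Ch(1_U\psi)=\lim_{s\to0}\bigl(\Ch(\psi)|_U+s\,df/f\bigr),
\]
where the plus sign denotes translation in the fibres of $T^*U$.
\end{enumerate}
Both limits are limits of cycles in $T^*X$.
\end{theorem}

\subsection{Orders of vanishing along a vector field}
Let $D$ be a nowhere vanishing vector field on $X$. The \emph{order} of a regular function $f$ at $p$ is the least $i\ge0$ with $D^if(p)\ne0$. It is infinite exactly when $f$ vanishes on the trajectory through $p$.

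\begin{theorem}[Gabrielov \cite{Gabrielov}]\label{gabrielov}
Let $f$ and $g$ be regular functions on $X$. For $k\ge1$, let $\psi_k$ be the nearby function of the family defined by
\[
D^i(f+\epsilon g)=0\qquad(0\le i<k).
\]
If $f$ has finite order $\mu$ at $p$, then $\mu=\sum_{k\ge1}\psi_k(p)$.
\end{theorem}

The reason is that $f+\epsilon g$ has $\mu$ zeros, counted with multiplicity, on each trajectory near $p$. One integrates this number over a transversal polydisc with respect to the Euler characteristic.

\section{Galois orbits and ranks}\label{sec:galois}

Here we pass from roots of unity to a variable. Let $V$ be as in Theorem~\ref{main}, and put $L=3n\delta$.

\begin{theorem}\label{lift}
There is an absolute constant $c_1>0$ for which the following holds. Let $J\ge c_1n^2\delta\log(2\delta)$. Let $A\subset\QQ^n$ be an affine subspace with $B_A\not\subset V$. Let $\Sigma$ be a finite subset of $A$, contained in a translate of $[0,1/J]^n$, with $\ee(\Sigma)\subset V$. Fix $v_0\in\Sigma$ and an integer $N\ge1$ with $N\Sigma\subset\ZZ^n$. Then there is a nonzero $F\in\CC[z]\otimes P_L(T_A)$ such that
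\[
F\bigl(z,z^{N(v-v_0)}\bigr)=0\qquad\text{for all }v\in\Sigma .
\]
\end{theorem}

We have no control over $N$, and the proportion $\varphi(N)/N$ of primitive $N$-th roots of unity can be arbitrarily small. The next lemma overcomes this. It uses only a weak consequence of \cite{AV}, or of \eqref{eq:martinez}: there is an absolute constant $c_0$ such that
\begin{equation}\label{eq:weak}
\mathcal N(s,E)\le(2E)^{(2s)^{c_0}}\qquad\text{for all }s,E\ge1 .
\end{equation}

\begin{lemma}\label{powers}
There is an absolute constant $c_2$ with the following property. Let $Y\subset\Gm^s$ be defined by polynomials with rational coefficients, of degree at most $E$. Let $\xi\in Y$ satisfy $\xi^N=1$. Then $\xi^k\in Y$ for at least $N/(c_2\log(2sE))$ residue classes $k$ modulo $N$.
\end{lemma}

\begin{proof}
Let $\xi T$ be a maximal torsion coset of $Y$ through $\xi$. Let $N_0$ be the order of $\xi$ in $\Gm^s/T$; it divides $N$. Since $T$ is defined over $\QQ$, the Galois conjugates of $\xi T$ are the cosets $\xi^kT$ with $k$ prime to $N_0$. There are $\varphi(N_0)$ of them, and they are all maximal torsion cosets of $Y$.

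This has two consequences. First, $\xi^k\in Y$ for at least a proportion $\varphi(N_0)/N_0$ of the classes $k$ modulo $N$. Second, $\varphi(N_0)\le\mathcal N(s,E)$. We conclude by \eqref{eq:weak} and the classical estimate $N_0/\varphi(N_0)=O(\log\log(16\varphi(N_0)))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lift}]
Put $H=\dim P_L(T_A)$. Choose a set $\mathcal U$ of $H$ exponents $u\in\ZZ_{\ge0}^n$, with $\sum u_i\le L$, such that the $x^u$ form a basis of $P_L(T_A)$. These monomials also form a basis of the space of functions on $B_A$ given by polynomials of degree at most $L$.

Some polynomial $f$ of degree at most $\delta$ vanishes on $V$ but not identically on $B_A$. As $B_A$ is irreducible, multiplication by $f$ is injective on functions on $B_A$. So the functions of degree at most $L$ on $B_A$ that vanish on $\ee(\Sigma)$ form a space of dimension at least $\dim P_{L-\delta}(T_A)$. By Lemma~\ref{hilbert}, the matrix $(\ee(v)^u)_{v\in\Sigma,u\in\mathcal U}$ has rank less than $H/2$.

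Let $a\in\QQ^n$ be the coordinatewise minimum of $\Sigma$, and consider
\[
M(z)=\bigl(z^{N\langle u,v-a\rangle}\bigr)_{v\in\Sigma,\;u\in\mathcal U}.
\]
The exponents are integers between $0$ and $NL/J$. Put $\zeta=e^{2\pi i/N}$. Then $M(\zeta)$ is obtained from the previous matrix by rescaling columns, so its rank is less than $H/2$. Likewise, rescaling the columns of $M(z)$ by powers of $z$ replaces $a$ by $v_0$. It therefore suffices to show that the columns of $M(z)$ are linearly dependent over $\CC(z)$.

Suppose that they are not. Choose $\Sigma_0\subset\Sigma$ with $H$ elements such that the corresponding square submatrix $M_0(z)$ has nonzero determinant $\Delta(z)$. Then
\begin{equation}\label{eq:degree}
\deg\Delta\le HNL/J .
\end{equation}
Let $Y\subset(\Gm^n)^{\Sigma_0}$ be the set of $(x_v)$ for which $(x_v^u)_{v\in\Sigma_0,u\in\mathcal U}$ has rank less than $H/2$. It is defined over $\QQ$ by minors, which have degree at most $HL$. Put $\xi=(\ee(v-a))_{v\in\Sigma_0}$. Then $\xi^k\in Y$ if and only if $M_0(\zeta^k)$ has rank less than $H/2$; in particular $\xi\in Y$.

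By Lemma~\ref{powers}, this rank condition holds for at least $N/\kappa$ classes $k$ modulo $N$, where $\kappa=c_2\log(2nH^2L)$. The order of vanishing of a determinant is at least the corank of the matrix. So $\Delta$ vanishes to order greater than $H/2$ at each of these $\zeta^k$. Comparing with \eqref{eq:degree}, we get $J<2L\kappa$. But $H\le(11\delta)^n$ gives $\kappa=O(n\log2\delta)$. This is a contradiction if $c_1$ is large enough.
\end{proof}

\section{One-parameter subgroups in a hypersurface}\label{sec:subgroups}

In this section and the next, $L$ is any positive integer and $T\subset\Gm^n$ is a subtorus of dimension $d\ge1$, with Lie algebra $\Lt\subset\CC^n$. We fix a nonzero $F\in\CC[z]\otimes P_L(T)$, whose degree in $z$ is arbitrary. We put
\[
q=2n+2,\qquad\lambda=4q^8L .
\]

\begin{theorem}\label{cover}
The set of $b\in\Lt\cap\ZZ^n$ for which $F(z,z^b)$ is identically zero is covered by finitely many proper affine subspaces $A'$ of $\Lt\cap\QQ^n$ such that
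\[
\sum_{A'}\deg(T_{A'})\,\lambda^{\dim A'}\le\deg(T)\,\lambda^d .
\]
\end{theorem}

To prove this we consider translates of one-parameter subgroups as well. Define
\[
Z=\{(a,b)\in T\times\Lt\;:\;F(e^t,ae^{tb})=0\text{ for all }t\in\CC\}.
\]
We will see in a moment that $Z$ is Zariski closed. For an irreducible subvariety $W$ of $T\times\Lt$, let $\deg_*W$ be the degree of its closure in $\PP^n\times\PP^d$ with respect to $\mathcal O(L,1)$. The following statement is proved in Section~\ref{sec:invariant}.

\begin{proposition}\label{invariant}
For $1\le j\le2d$ we have
\[
\sum_W\deg_*W\le q^{2j+2}\deg_*(T\times\Lt),
\]
where $W$ runs through the irreducible components of $Z$ of codimension $j$ in $T\times\Lt$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{cover}]
Write $F=\sum_{(i,u)\in I}F_{i,u}z^ix^u$, where $I$ is a finite set of pairs consisting of an integer and a character of $T$, and all $F_{i,u}$ are nonzero. To a partition $\pi$ of $I$ we attach two sets:
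\begin{align*}
A_\pi&=\{b\in\Lt: i+\langle u,b\rangle\text{ is constant on each block of }\pi\},\\
Y_\pi&=\Bigl\{a\in T:\sum_{(i,u)\in I'}F_{i,u}a^u=0\text{ for each block }I'\text{ of }\pi\Bigr\}.
\end{align*}
Distinct exponential functions of $t$ are linearly independent, so $Z=\bigcup_\pi Y_\pi\times A_\pi$. Hence each irreducible component $W$ of $Z$ has the form $Y\times A_\pi$, with $Y$ an irreducible component of $Y_\pi$. The set $A_\pi$ is the complexification of an affine subspace $A'$ of $\Lt\cap\QQ^n$. This subspace is proper, since $A_\pi=\Lt$ would force all blocks to be singletons, and then $Y_\pi$ would be empty. If $F(z,z^b)=0$, then $(1,b)\in Z$. So the subspaces $A'$ attached to the components $W$ cover the set in the theorem.

We now bound their degrees. The torus $T_{A'}$ is the identity component of the subgroup of $T$ defined by $x^u=x^{u'}$, for all $(i,u)$ and $(i',u')$ in a common block. It preserves $Y_\pi$, and therefore $Y$. In particular $\dim Y\ge\dim A'$. If $A'$ has codimension $l$ and $W$ has codimension $j$, we thus have $1\le l\le j\le2l$. For $y\in Y$, the coset $yT_{A'}$ is a component of the subset of $Y$ cut out by the binomials $y^{u'}x^u-y^ux^{u'}$. These have degree at most $L$, so \S\ref{sub:degrees}(1) gives
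\begin{equation}\label{eq:torusdegree}
\deg(T_{A'})L^{\dim A'}\le\deg(Y)L^{\dim Y}.
\end{equation}
Moreover,
\[
\deg_*W=\binom{\dim Y+\dim A'}{\dim A'}\deg(Y)L^{\dim Y},
\qquad
\deg_*(T\times\Lt)=\binom{2d}{d}\deg(T)L^d .
\]
The second binomial coefficient is at most $(2d)^j$ times the first, as one sees by raising the two dimensions one unit at a time. Proposition~\ref{invariant} and \eqref{eq:torusdegree} now give, for each $l\ge1$,
\[
\sum_{\dim A'=d-l}\deg(T_{A'})L^{d-l}
\le\sum_{j=1}^{2l}q^{3j+2}\deg(T)L^d
\le2q^{8l}\deg(T)L^d .
\]
Multiply by $(4q^8)^{d-l}$ and sum over $l$. Since $\sum_{l\ge1}2\cdot4^{-l}<1$, the theorem follows.
\end{proof}

\section{Degrees of invariant subvarieties}\label{sec:invariant}

This section is devoted to the proof of Proposition~\ref{invariant}. Fix $j$. The letter $W$ will range over the components of $Z$ of codimension $j$, and we put $r=2d-j=\dim W$.

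\subsection{Making the order finite}
Let $X=\Gm\times T\times\Lt$, with coordinates $(z,x,b)$. It is an algebraic group of dimension $\nu=2d+1$. We identify $T\times\Lt$ with the divisor $z=1$, and we denote the complement of this divisor by $U$. The vector field
\[
D=z\frac{\partial}{\partial z}+\sum_{i=1}^nb_ix_i\frac{\partial}{\partial x_i}
\]
is tangent to $X$ and vanishes nowhere. Its trajectory through $(1,a,b)$ is $t\mapsto(e^t,ae^{tb},b)$. Thus $Z$ is the set of points of $T\times\Lt$ where $F$ has infinite order.

The closed subsets $F=DF=\cdots=D^iF=0$ of $T\times\Lt$ decrease with $i$, so they equal $Z$ for all $i\ge i_0$, say. Let $\mu_0$ be the function on $X$ that is the order of $F$ on $(T\times\Lt)\setminus Z$ and is zero elsewhere. It is constructible and bounded by $i_0$.

Take an integer $K$ larger than $i_0$, $\nu$ and $\deg_zF$. Along a trajectory starting on $T\times\Lt$, the function $(z-1)^K$ has order exactly $K$. So on $T\times\Lt$ the order of
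\[
F_K=F+(z-1)^K
\]
is $\mu_0+K1_Z$.

For a polynomial $g(z)$ of degree at most $\nu$, and for $1\le k\le\nu+1$, let $X_{k,\epsilon}\subset X$ be defined by
\[
G_0=\cdots=G_{k-1}=0,\qquad G_i=D^i(F_K+\epsilon g).
\]
At every point of $X$, the linear map $g\mapsto(g,Dg,\dots,D^\nu g)\in\CC^{\nu+1}$ is bijective. By generic smoothness we can therefore fix $g$ so that, for all but finitely many $\epsilon$ and for all $k$, the differentials $dG_0,\dots,dG_{k-1}$ are independent at every point of $X_{k,\epsilon}$. In particular $X_{\nu+1,\epsilon}$ is empty.

Let $\psi_k$ be the nearby function of the family $X_{k,\epsilon}$. Theorem~\ref{gabrielov}, applied at the points of $T\times\Lt$, gives an identity of functions on $X$:
\[
\mu_0+K1_Z=\sum_{k=1}^{\nu}(\psi_k-1_U\psi_k).
\]
Taking the coefficient of $\Eu_W$, we find
\begin{equation}\label{eq:coefficient}
m_W(\mu_0)+K\le\sum_{k=1}^{\nu}\bigl(|m_W(\psi_k)|+|m_W(1_U\psi_k)|\bigr).
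\end{equation}

\begin{lemma}\label{critical}
Let $\psi$ be either $\psi_k$ or $1_U\psi_k$. Then
\[
\sum_W|m_W(\psi)|\deg_*W\le(K+1)(j+1)\,k^j\binom{\nu}{j+1-k}\deg_*(T\times\Lt),
\]
where the binomial coefficient is zero if $k>j+1$.
\end{lemma}

Let us admit the lemma for the moment. Multiply \eqref{eq:coefficient} by $\deg_*W$, sum over $W$, and divide by $K$. Neither $\mu_0$ nor the components $W$ depend on $K$. Letting $K$ tend to infinity, we obtain
\[
\frac{\sum_W\deg_*W}{\deg_*(T\times\Lt)}
\le2(j+1)^{j+1}\sum_{i=0}^{j}\binom{\nu}{i}
\le2\nu^{j+1}(\nu+1)^j\le q^{2j+2},
\]
because $j+1\le\nu<q$. This is Proposition~\ref{invariant}.

\subsection{Proof of Lemma~\ref{critical}}
Let $\Lambda_\epsilon$ be the conormal bundle of $X_{k,\epsilon}$, and put $\omega_1=dz/(z-1)$. Define
\[
\Lambda=\lim_{\epsilon\to0}\Lambda_\epsilon,\qquad
\Lambda'=\lim_{s\to0}\bigl(\Lambda|_U+s\omega_1\bigr).
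\]
These are effective cycles of dimension $\nu$ in $T^*X$. By Theorem~\ref{cc}, they equal $(-1)^{\nu-k}\Ch(\psi_k)$ and $(-1)^{\nu-k}\Ch(1_U\psi_k)$. So $T_W^*X$ occurs in them with multiplicities $|m_W(\psi_k)|$ and $|m_W(1_U\psi_k)|$, respectively.

We detect these multiplicities by intersecting with a test variety. Let $h_1,\dots,h_r$ be general polynomials of degree at most $L$ in $x$ and at most $1$ in $b$, not involving $z$. Let $\omega$ be a general invariant one-form on the group $X$. Put
\[
\Gamma=\Bigl\{(p,\xi)\in T^*X: h_1(p)=\cdots=h_r(p)=0,\ \ \xi\in\omega(p)+\sum_{i=1}^r\CC\,dh_i(p)\Bigr\}.
\]
By Bertini's theorem, the $dh_i$ are independent on the common zero set of the $h_i$. So $\Gamma$ is smooth of dimension $\nu$.

The equations $h_i=0$ cut $W$ transversally in $\deg_*W$ smooth points. At such a point $p$ we have
\[
T_p^*X=(T_W^*X)_p\oplus\bigoplus_{i=1}^r\CC\,dh_i(p).
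\]
Hence $\Gamma\cap T_W^*X$ has exactly one point above $p$, namely the projection of $\omega(p)$ to the first summand. The components of $\Lambda$ and $\Lambda'$ other than $T_W^*X$ meet $T_W^*X$ in a proper closed subset. Since the $h_i$ are general, this subset contains none of the fibres $(T_W^*X)_p$ under consideration. Since $\omega$ is general, it contains none of our points. We conclude that $\sum_W|m_W(\psi)|\deg_*W$ is at most the number of isolated points, counted with multiplicity, in which $\Gamma$ meets $\Lambda$ if $\psi=\psi_k$, or $\Lambda'$ if $\psi=1_U\psi_k$.

Now apply \S\ref{sub:degrees}(3). In the first case we may replace $\Lambda$ by $\Lambda_\epsilon$ for small $\epsilon\ne0$. In the second case we first replace $\Lambda'$ by $\Lambda|_U+s\omega_1$ for a small $s\ne0$, and then, with $s$ fixed, by $\Lambda_\epsilon|_U+s\omega_1$. None of these replacements decreases the count. So it suffices to bound the number of isolated solutions $(p,\alpha,\beta)\in X\times\CC^r\times\CC^k$, with multiplicity, of the system
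\begin{equation}\label{eq:system}
\begin{gathered}
h_1=\cdots=h_r=0,\qquad G_0=\cdots=G_{k-1}=0,\\
\omega+\sum_{i=1}^r\alpha_i\,dh_i=\sum_{i=0}^{k-1}\beta_i\,dG_i+s\omega_1 .
\end{gathered}
\end{equation}
Here $s=0$ in the first case, and $p$ is restricted to $U$ in the second. Indeed, $\alpha$ and $\beta$ are fibre coordinates on the smooth varieties $\Gamma$ and $\Lambda_\epsilon$, so \eqref{eq:system} defines the intersection as a scheme.

We write the last line of \eqref{eq:system} as $\nu$ scalar equations, by pairing it with $z\partial/\partial z$ and with bases of the invariant vector fields on $T$ and on $\Lt$. If $s\ne0$, we multiply the first of these equations by $z-1$. Invariant vector fields do not increase the degrees in $z$, $x$ or $b$. The operator $D$ increases only the degree in $b$, and by at most one.

Compactify $X\times\CC^{r+k}$ to $\PP^1\times\overline T\times\PP^d\times\PP^{r+k}$, where $\overline T$ is the closure of $T$ in $\PP^n$. Let $\tau$ and $\theta$ be the hyperplane classes of the first and last factors, and let $\eta$ be the class of $\mathcal O(L,1)$ on $\overline T\times\PP^d$. Put $\gamma=k\eta+(K+1)\tau$. Then \eqref{eq:system} consists of $r$ sections of class $\eta$, $k$ sections of class $\gamma$, and $\nu$ sections of class $\gamma+\theta$. By \S\ref{sub:degrees}(2), and since $\nu-r=j+1$, the number of isolated solutions is at most
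\[
\eta^r\gamma^k(\gamma+\theta)^\nu
=\binom{\nu}{r+k}\eta^r\gamma^{j+1}\theta^{r+k}
=\binom{\nu}{j+1-k}(j+1)(K+1)k^j\deg_*(T\times\Lt).
\]
The last equality uses $\tau^2=0$, $\eta^{2d+1}=0$ and $\tau\eta^{2d}\theta^{r+k}=\deg_*(T\times\Lt)$. This proves the lemma. \qed

\section{Proof of the main result}\label{sec:proof}

\subsection{The upper bound}
Let $V$ be as in Theorem~\ref{main}. Put
\[
L=3n\delta,\qquad\lambda=4(2n+2)^8L,\qquad J=\lceil c_1n^2\delta\log(2\delta)\rceil,
\]
and give an affine subspace $A\subset\QQ^n$ the weight $w(A)=\deg(T_A)\lambda^{\dim A}$.

\begin{proposition}\label{box}
Let $\Sigma$ be a finite subset of an affine subspace $A\subset\QQ^n$. Suppose that $\Sigma$ lies in a translate of $[0,1/J]^n$ and that $\ee(\Sigma)\subset V$. Then $\Sigma$ is covered by affine subspaces $A_i\subset A$ with $B_{A_i}\subset V$ and $\sum_iw(A_i)\le w(A)$.
\end{proposition}

\begin{proof}
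We use induction on $\dim A$, and we may assume that $\Sigma$ is nonempty. If $B_A\subset V$, then $A$ itself is a suitable cover. This includes the case $\dim A=0$.

Otherwise, choose $v_0$ and $N$ as in Theorem~\ref{lift}, and let $F$ be the polynomial that it provides. Theorem~\ref{cover}, applied to $F$ and $T_A$, gives affine subspaces $A'$ that cover $N(\Sigma-v_0)$. The subspaces $A''=v_0+N^{-1}A'$ are properly contained in $A$ and cover $\Sigma$. As $T_{A''}=T_{A'}$, their weights add up to at most $w(A)$. It remains to apply the induction hypothesis to $\Sigma\cap A''$ in each $A''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A finite set of torsion points of $V$ is the image under $\ee$ of a finite subset of $[0,1)^n\cap\QQ^n$. Divide $[0,1)^n$ into $J^n$ cubes of side $1/J$. In each of them apply Proposition~\ref{box} with $A=\QQ^n$, whose weight is $\lambda^n$. Translation preserves degrees, and $\delta\le\lambda$. So our finite set is covered by torsion cosets $B'\subset V$ with
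\[
\sum\deg(B')\delta^{\dim B'}\le(J\lambda)^n\le\bigl(c\,n^{11}\delta^2\log(2\delta)\bigr)^n .
\]
Proposition~\ref{finite} completes the proof.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Corollary~\ref{order}]
The upper bound follows from Theorem~\ref{main}. For the lower bound, let $p$ be the largest prime not exceeding $n+1$. Then $p\ge3$, and $p-1\ge n/2$ by Bertrand's postulate. Define $V$ by
\[
1+x_1^\delta+\cdots+x_{p-1}^\delta=0,\qquad x_i^\delta=1\quad(p\le i\le n).
\]
There are $(p-1)!\,\delta^n$ points $a\in V$ for which $a_1^\delta,\dots,a_{p-1}^\delta$ are the primitive $p$-th roots of unity in some order.

Each of these points is a maximal torsion coset. Indeed, suppose that $az^b\in V$ for all $z$, with $b\in\ZZ^n$. Then $b_i=0$ for $i\ge p$. The constant term in $z$ of the first equation is a vanishing sum of distinct $p$-th roots of unity, one of which is $1$. Such a sum must contain all $p$-th roots of unity, so $b=0$.

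Thus $\mathcal N(n,\delta)\ge(p-1)!\,\delta^n$, which is at least $(n\delta)^{c'n}$ for an absolute constant $c'>0$.
\end{proof}

\end{document}
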